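# The Riemann hypothesis for higher-rank zeta functions of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weng's conjecture that the rank $n$ zeta function of a curve over a finite field satisfies the Riemann hypothesis, for every curve and every $n$. For number fields $F$, we prove the Riemann hypothesis for Weng's $SL_n$ zeta function for all but finitely many pairs $(F,n)$.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$. Weng [W1] defined

$$\widehat\zeta_{X,n}(s)=\sum_V\frac{q^{h^0(V)}-1}{|\mathrm{Aut}\,V|}\;q^{-s(\deg V-n(g-1))},$$

where $V$ runs over the semistable bundles of rank $n$ whose degree is divisible by $n$. With $T=q^{-ns}$, this equals $T^{1-g}P_{X,n}(T)/((1-T)(1-q^nT))$ for a polynomial $P_{X,n}$ of degree $2g$.

**Conjecture** (Weng [W1]; [W3, Conjecture 1.1]). All zeros of $\widehat\zeta_{X,n}$ lie on $\operatorname{Re}s=1/2$.

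The conjecture was known for:

- $n=1$ (Weil);
- $n=2$ (Yoshida, see [W2]);
- $n=3$ (Weng [W3]);
- $g=1$ and all $n$ (Weng–Zagier [WZ1]).

For $g=0$ there are no zeros. We settle all remaining cases.

**Theorem A.** *For every $q$, every curve of genus $g\ge2$ and every $n\ge 2$, the zeros of $P_{X,n}$ are simple and lie on $|T|=q^{-n/2}$. Hence Weng's conjecture holds for all curves and all ranks.*

Weng also attached an $SL_n$ zeta function to each number field $F$ [W4]. We recall its definition in §6. Its Riemann hypothesis was known for $n=2$ (Lagarias–Suzuki [LS], Ki, Weng [W5]), and over $\mathbb Q$ for $n\le5$ (Suzuki, Ki; see [KKS]). For general $n$, Ki, Komori and Suzuki [KKS] proved over $\mathbb Q$ that all but finitely many zeros lie on the critical line.

**Theorem B.** *For all but finitely many pairs $(F,n)$ with $n\ge3$, all zeros of the $SL_n$ zeta function of $F$ are simple and lie on the critical line. In particular, this holds for every $F$ once $n$ exceeds an absolute constant.*

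Theorem B is unconditional. We do not decide the finitely many remaining pairs.

**Method.** Following Zagier [Z] and Laumon–Rapoport [LR], Ho and Liu [HL, §4.3 and Appendix A] invert the Harder–Narasimhan recursion. This writes the semistable stratum as an alternating sum, over parabolic subgroups, of full stacks of Levi bundles. They use that sum to compute Betti numbers. We use it to locate zeros.

For bundles with a section, the inversion gives formula (3) below. The two terms with the largest Levi factor oscillate just often enough on the critical line to account for every zero. We show that they determine the sign at their extrema. The central point, where individual terms can have poles, is handled by a recursion in the rank.

## 2. The inverted formula

In §§2–5 we assume $g\ge2$. Put $r(s)=q^{s-1/2}+q^{1/2-s}$. By Weil's theorem there are $t_1,\dots,t_g\in[-2,2]$ such that

$$\xi(s):=q^{(g-1)s}\zeta_X(s)=\frac{\sqrt q\;\Xi(s)}{(q^s-1)(1-q^{1-s})},\qquad \Xi(s)=q^{(g-1)/2}\prod_{\nu=1}^g\bigl(r(s)-t_\nu\bigr).\tag{1}$$

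We have $\xi(1-s)=\xi(s)$ and $\#X(\mathbb F_q)=q+1-\sqrt q\sum t_\nu$. Define positive numbers

$$\xi_1=\lim_{s\to1}(1-q^{1-s})\xi(s),\qquad \xi_k=\xi(k)\ \ (k\ge2),\qquad v_k=\xi_1\cdots\xi_k .$$

We work with $Z_n(z)=q^{-\binom n2(g-1)}\widehat\zeta_{X,n}(z/n)$, whose critical line is $\operatorname{Re}z=\sigma:=n/2$.

Riemann–Roch and Serre duality give [W3, Theorem 1.2]

$$Z_n(z)=Z_n^0(z)+\beta_n\Bigl(\frac1{1-q^{n-z}}-\frac1{1-q^{-z}}\Bigr),\qquad Z_n^0(z)=\alpha_{n,0}+\sum_{d=1}^{g-1}\alpha_{n,d}\bigl(q^{dz}+q^{d(n-z)}\bigr).\tag{2}$$

Here $\alpha_{n,d}\ge0$ and $\beta_n>0$ are weighted counts of semistable bundles.

The following formula is due to Mozgovoy–Reineke [MR, Theorem 7.2] and Weng–Zagier [WZ2]. It is stated in this form in [W3, §1.3]:

$$Z_n(z)=\sum_{\substack{i+j=n-1\\ i,j\ge0}}a_i(z)\,\xi(z-i)\,a_j(n-z),\tag{3}$$

where $a_0=1$ and

$$a_i(z)=\sum_{\substack{k_1+\dots+k_p=i\\ k_l\ge1}}\frac{v_{k_1}\cdots v_{k_p}}{\prod_{l<p}(1-q^{k_l+k_{l+1}})}\cdot\frac1{1-q^{z-i+k_p}} .$$

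Separating the last part $k_p$ gives, for $i\ge1$,

$$a_i(z)=\sum_{m=0}^{i-1}\frac{v_{i-m}\,a_m(i)}{1-q^{z-m}}.\tag{4}$$

**Lemma 1.** *Put $b_k=(q^k-1)\lim_{z\to+\infty}(1-q^z)a_k(z)$. Then*

$$(q^i-1)(1-q^z)\,a_i(z)=\sum_{k=1}^ib_k\,a_{i-k}(z-k).\tag{5}$$

*This holds for arbitrary numbers $v_k$ and any real $q>1$.*

*Proof.* We use the uniqueness argument familiar from the theory of Baker–Akhiezer functions. Write $A_i(q^x)=a_i(x+i)$ and $A(Y,y)=\sum_iA_i(Y)y^i$. By (4),

$$A(Y,y)=1+\sum_{k\ge1}\frac{v_ky^kA(q^k,y)}{1-q^kY}.$$

Choose $W(y)=1+\sum_{k\ge1}W_ky^k$ so that every $y$-coefficient of

$$G(Y,y)=(Y+1)A(Y,y)-YA(Y,qy)-W(y)A(Y,y/q)$$

vanishes at $Y=\infty$. Computing the residues at $Y=q^{-k}$ gives

$$G(Y,y)=\sum_{k\ge1}\frac{v_k(y/q)^kG(q^k,y)}{1-q^kY}.$$

Induction on the degree in $y$ shows that $G=0$. The coefficient of $y^i$, multiplied by $q^i$, is (5) with $q^kW_k$ in place of $b_k$. Letting $z\to+\infty$ shows that $q^kW_k=b_k$. ∎

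Comparing the poles of (2) and (3) at $z=n$ recovers Zagier's formula

$$\beta_n=\sum_{i<n}v_{n-i}a_i(n)=a_n(-\infty).$$

With $\beta_0=1$, letting $z\to-\infty$ in (5) therefore gives

$$(q^n-1)\beta_n=\sum_{k=1}^nb_k\beta_{n-k}.\tag{6}$$

## 3. Sizes of the coefficients

Put $x_k=\xi_k/\xi_{k+1}$. For $i,j\ge1$ with $i+j=N$, put

$$\gamma_{ij}=\frac{v_iv_j}{v_N}=\prod_{k=1}^{N-1}x_k^{\min(k,\,i,\,j,\,N-k)},\qquad \Gamma_N=\max_{i+j=N}\gamma_{ij}.\tag{7}$$

For real $s\ge1/2$ let

$$w(s)=\frac{r(s)+2}{r(s+1)+2}=\frac{\cosh^2\bigl(\tfrac12(s-\tfrac12)\log q\bigr)}{\cosh^2\bigl(\tfrac12(s+\tfrac12)\log q\bigr)}.$$

This decreases in both $s$ and $q$. For $q=3$ we have $w(1)<0.5833$. For $q=2$, the values $w(1),\dots,w(4)$ are less than $0.79532,\ 0.66151,\ 0.58451,\ 0.54323$ respectively.

**Lemma 2.** *(a) If $q\ge3$, then $\Gamma_2=x_1\le3/4$ and $\Gamma_N\le0.6$ for $N\ge3$. If also $g\ge3$, then $\Gamma_N\le0.6\,(0.342)^{g-3}$ for $N\geq 3$.*

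*(b) If $q=2$, the following upper bounds hold.*

| quantity | for all $g\ge2$ | for $g\ge3$ |
|---|---|---|
| $x_1=\gamma_{11}$ | $0.844$ | |
| $x_2$ | $1.326$ | $1.014\,(0.662)^{g-3}$ |
| $x_2^2x_3$ | $1.345$ | $0.513\,(0.585)^{g-3}$ |
| $\gamma_{12}$ | $1.119$ | |
| $\gamma_{13}$ | $0.856$ | $0.382\,(0.585)^{g-3}$ |
| $\gamma_{22}$ | $1.135$ | |
| $\Gamma_N$, $N\ge5$ | $0.53$ | $0.136\,(0.168)^{g-3}$ |

*Proof.* Write $r_k=r(k)$. By (1),

$$x_k=D_k\prod_\nu\frac{r_k-t_\nu}{r_{k+1}-t_\nu},\qquad D_1=q-q^{-1},\qquad D_k=\frac{q^{k+1}-1}{q^k-q}\ \ (k\ge2).$$

The logarithm of a factor is $-\int_{r_k}^{r_{k+1}}dr/(r-t)$, which is decreasing and concave in $t\le2$. Hence

$$x_k\le D_k\,w(k)^g.\tag{8}$$

A curve of genus 2 is a double cover of $\mathbb P^1$, so it has at most $2(q+1)$ rational points. This says that $t_1+t_2\ge-r_1$. By concavity, for $g=2$,

$$x_k\le\bar x_k:=D_k\Bigl(\frac{r_k+r_1/2}{r_{k+1}+r_1/2}\Bigr)^2 .$$

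Since $3/(r+2)\ge2/(r+r_1/2)$ for $r\ge2$, we have $D_kw(k)^3\le\bar x_k$. Thus $x_k\le\bar x_k$ for all $g\ge2$, and $x_k\le\bar x_kw(k)^{g-3}$ for $g\ge3$. Explicitly,

$$\bar x_1=\frac{9(q-q^{-1})}{(2q-1+2q^{-1})^2},\qquad \bar x_k\le\frac{\bigl(1+\frac{q+1}{2q^k}+q^{1-2k}\bigr)^2}{q\,(1-q^{1-k})}\quad(k\ge2).$$

The last bound decreases in both $q$ and $k$.

For $q=3$ we have $\bar x_1=216/289<3/4$. For $q\ge4$ we have $\bar x_1<9q/(2q-1)^2\le36/49$. For $q\ge3$ and $k\ge2$ we have $\bar x_k<0.8$. Now (a) follows from (7).

For $q=2$,

$$\bar x_1=\tfrac{27}{32},\quad \bar x_2=\tfrac{224}{169},\quad \bar x_3=\tfrac{1690}{2209},\quad \bar x_4<0.6107,\quad \bar x_k<1\ \ (k\ge5).$$

The numbers $D_kw(k)^3$ for $k=1,\dots,4$ are less than $0.7547,\ 1.0132,\ 0.4993,\ 0.355$. For $N\geq5$, (7) gives $\Gamma_N\le x_1x_2x_3x_4\max(1,x_2x_3)$. The table now follows from (7) and (8). ∎

For $i\ge1$ write $a_i(z)=v_ih_i(z)/(1-q^z)$. Then (4) becomes

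$$h_i(z)=1-\sum_{m=1}^{i-1}c_{im}\,\mu_m(z),\qquad \mu_m(z)=\frac{q^z-1}{q^{z-m}-1},\qquad c_{im}=\frac{\gamma_{m,i-m}\,h_m(i)}{q^i-1}.\tag{9}$$

Put $e_i=\sum_mc_{im}q^m$. Then $b_i=(q^i-1)v_i(1-e_i)$.

**Lemma 3.** *All $c_{im}$ are positive. For $i\geq2$ we have $e_i\le\Gamma_i/(q-1)$ and $e_i\le0.7$. For $q=2$,*

$$7c_{31}\le1.119,\quad 7c_{32}\le0.427,\quad 15c_{41}\le0.856,\quad 15c_{42}\le0.471,\quad 15c_{43}\le0.856.\tag{10}$$

*Proof.* We use induction on $i$, proving at the same time that $0<h_i(z)\le1$ for real $z\ge i+1$. We start from $h_1=1$.

The inductive hypothesis gives $0<c_{im}\le\gamma_{m,i-m}/(q^i-1)$. Hence $e_i\le\Gamma_i/(q-1)$, which is less than $0.7$ unless $q=2$ and $i\le4$.

For $q=2$ we have $e_2=2x_1/3<0.7$. Moreover,

$$7c_{32}=x_2\,x_1\bigl(1-\tfrac79x_1\bigr)\le\tfrac9{28}x_2,\qquad 15c_{42}=x_2^2x_3\,x_1\bigl(1-\tfrac57x_1\bigr)\le\tfrac7{20}x_2^2x_3 .$$

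This gives (10), and so $e_3<0.57$ and $e_4<0.697$.

Finally, for $z\ge i+1$ and $m<i$ we have $0<\mu_m(z)\le\frac43q^m$. Thus $1\ge h_i(z)\ge1-\frac43e_i>0$. ∎

## 4. The central value

**Proposition 4.** *For $n\ge2$ we have $Z_n(n/2)<0$.*

*Proof.* For a sequence of functions $f=(f_m)$ with $f_m=0$ for $m\le0$, put

$$\mathcal D(f)=(1-q^{n-z})\sum_{k\ge1}b_kf_{n-k}(z-k)+(1-q^z)\sum_{l\ge1}b_lf_{n-l}(z)+\sum_{k,l\ge1}b_kb_lf_{n-k-l}(z-k).$$

For $i+j=n-1$ we have $q^{n-1}-1=(q^i-1)+(q^j-1)+(q^i-1)(q^j-1)$. Applying (5) to both outer factors in (3) therefore gives the recursion

$$(q^{n-1}-1)(1-q^z)(1-q^{n-z})Z_n(z)=\mathcal D(Z).\tag{11}$$

We first compute the contribution of the polar parts $P_m=Z_m-Z_m^0$. Consider the upper triangular matrices, indexed by $0\le i\le j\le n$,

$$\mathbf b=(b_{j-i}),\quad \mathbf B=(\beta_{j-i}),\quad \mathbf B'=(q^{j-i}\beta_{j-i}),\quad \mathbf P=(P_{j-i}(z-i)),\quad \mathbf U=\operatorname{diag}(q^{z-i}),$$

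with $b_0=0$. By (6), $\mathbf B'=(1+\mathbf b)\mathbf B=\mathbf B(1+\mathbf b)$. Also $\mathbf{UB}=\mathbf B'\mathbf U$. Hence

$$(1+\mathbf b-\mathbf U)\mathbf B=\mathbf B'(1-\mathbf U),\qquad \mathbf B(1+\mathbf b-\mathbf U^{-1})=(1-\mathbf U^{-1})\mathbf B'.$$

By (2), $\mathbf P=\mathbf B\Delta-\Delta\mathbf B$ with $\Delta=(1-\mathbf U^{-1})^{-1}$. Therefore

$$(1+\mathbf b-\mathbf U)\,\mathbf P\,(1+\mathbf b-\mathbf U^{-1})=-\mathbf B'\mathbf U(1+\mathbf b-\mathbf U^{-1})-(1+\mathbf b-\mathbf U)\mathbf B'=-\mathbf{bB}'.$$

The $(0,n)$ entry on the left is $\mathcal D(P)-(q^n-1)\beta_n=\mathcal D(P)-(\mathbf{bB})_{0n}$. All $b_k$ with $k\geq1$ are positive by Lemma 3, so

$$\mathcal D(P)=-(\mathbf b^2\mathbf B)_{0n}<0.$$

Now set $z=\sigma$. By (2), on the real axis $Z_m^0(z)$ is a nonnegative, nondecreasing function of $|z-m/2|$. Hence

$$Z^0_{n-k}(\sigma-k)=Z^0_{n-k}(\sigma),\qquad Z^0_{n-k-l}(\sigma-k)\le Z^0_{n-k-l}(\sigma).$$

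It follows that

$$\mathcal D(Z^0)\le\sum_{N=1}^{n-1}\Bigl(\sum_{k+l=N}b_kb_l-2(q^{\sigma}-1)b_N\Bigr)Z^0_{n-N}(\sigma).$$

For $k+l=N$, the ratio $(q^k-1)(q^l-1)/(q^N-1)$ is at most $1$. It is at most $3/5$ when $q=2$ and $N\le4$. By Lemmas 2 and 3,

$$b_kb_l\le\tfrac34(q^N-1)v_N\le\tfrac52b_N .$$

Since $\frac52(N-1)\le2(2^{(N+1)/2}-1)\le2(q^\sigma-1)$ for $1\le N<n$, we get $\mathcal D(Z^0)\le0$. The proposition now follows from (11). ∎

## 5. Proof of Theorem A

Let $z=\sigma+\mathrm i\theta/\log q$ with $0\le\theta\le\pi$, so that $n-z=\bar z$. By (2), $Z_n(z)$ is real on this line. Also, $(1-q^z)(1-q^{n-z})Z_n(z)$ is a nonzero real Laurent polynomial in $q^z$ with exponents in $[-g,g]$. **It therefore suffices to find $g$ distinct zeros with $0<\theta<\pi$.** Their conjugates supply the other $g$.

Put $R=q^{(n-1)/2}$. Then $r(z)=Re^{\mathrm i\theta}+R^{-1}e^{-\mathrm i\theta}$ traces the upper half of an ellipse around $[-2,2]$. Let $\varphi_\nu=\arg(r(z)-t_\nu)\in[0,\pi]$. The phase $\Phi=\sum\varphi_\nu$ of $\Xi(z)$ runs continuously from $0$ to $g\pi$.

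For real $s$,

$$|r(s+\mathrm i\theta/\log q)-2\cos\vartheta|^2=\bigl(r(s)-2\cos(\theta-\vartheta)\bigr)\bigl(r(s)-2\cos(\theta+\vartheta)\bigr).$$

Hence, for $1\le i\le(n-1)/2$,

$$\rho_i:=\Bigl|\frac{\Xi(z-i)}{\Xi(z)}\Bigr|\le\Bigl(\frac{r(\sigma-i)+2}{r(\sigma)+2}\Bigr)^g\le w(\sigma-1)^g<1.\tag{12}$$

Define the main term

$$M=\frac{\xi(z)}{1-q^{\bar z}}=-\frac{\sqrt q\;\Xi(z)}{|q^z-1|^2\,(1-q^{1-z})}.$$

For $\theta>0$, formula (3) reads

$$\frac{Z_n(z)}{v_{n-1}}=2\operatorname{Re}\bigl(M\,h_{n-1}(\bar z)\bigr)+\sum_{\substack{i+j=n-1\\ i,j\ge1}}\gamma_{ij}\,\frac{h_i(z)\,h_j(\bar z)\,\xi(z-i)}{|q^z-1|^2}.\tag{13}$$

We include ranks 2 and 3 in order to obtain simplicity of the zeros there too.

### 5.1. Rank 2

By (13), $Z_2(z)$ is a nonzero multiple of $\sin(\Phi+\theta/2)$. The angle runs from $0$ to $g\pi+\pi/2$, which gives $g$ zeros in $(0,\pi)$.

### 5.2. Rank 3

Put $c=x_1/(q^2-1)$, so that $c<1/3$ and $cq<1$. By (13), $Z_3(z)$ is a negative multiple of

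$$f(\theta)=2\operatorname{Re}\Bigl[\Xi(z)\bigl(q(1-cq)-(1-c)\sqrt q\,e^{\mathrm i\theta}\bigr)\Bigr]+x_1\Xi(z-1).$$

Choose $0<\theta_1<\dots<\theta_g<\pi$ with $\Phi(\theta_k)=(k-\frac12)\pi$. We claim that $\rho_1\le\sqrt2\sin\theta$ at these points.

This is clear on $[\pi/4,3\pi/4]$. The substitution $(\theta,t_\nu)\mapsto(\pi-\theta,-t_\nu)$ preserves $\rho_1$ and replaces $\Phi$ by $g\pi-\Phi$. So it is enough to prove $\rho_1\le\tan\theta$ when $\theta\le\pi/4$ and $\Phi\ge\pi/2$. We have

$$\rho_1=\prod_\nu\frac{|2\cos\theta-t_\nu|}{|r(z)-t_\nu|},\qquad r(z)=(q+q^{-1})\cos\theta+\mathrm i(q-q^{-1})\sin\theta,$$

and every factor is at most 1.

- If some $t_\nu>2\cos\theta$, its factor is at most $2(1-\cos\theta)/(\frac32\sin\theta)\le\tan\theta$.
- Otherwise every $\varphi_\nu$ is less than $\pi/2$. The $\nu$-th factor equals $\cos\varphi_\nu-\kappa\sin\varphi_\nu\le e^{-\kappa\varphi_\nu}$, where $\kappa=\frac{q-1}{q+1}\cot\theta\ge\frac13\cot\theta$. So $\rho_1\le e^{-\kappa\pi/2}\le2/(e\pi\kappa)\le\tan\theta$.

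This proves the claim.

At $\theta_k$, the first term of $f$ is $2(-1)^{k-1}(1-c)\sqrt q\,|\Xi(z)|\sin\theta_k$. It dominates the second term, because $2(1-c)\sqrt q>\sqrt2\,x_1$. At $\theta=\pi$, the first term has sign $(-1)^g$ and modulus greater than $|\Xi(z)|$, so it again dominates. Thus $f$ changes sign $g$ times.

### 5.3. Rank $n\ge4$: reduction to an inequality

The phase of $-M$ is $\Theta=\Phi-\arg(1-q^{1-z})\le\Phi$. It runs continuously from $0$ to $g\pi$. Choose

$$0=\theta_0<\theta_1<\dots<\theta_g=\pi\qquad\text{with}\qquad\Theta(\theta_k)=k\pi .$$

At $\theta_k$, the number $M$ is real with sign $(-1)^{k+1}$. It suffices to show that $Z_n$ has the same sign there. For $k=0$ this is Proposition 4.

Fix $\theta=\theta_k$ with $k\ge1$. Dividing (13) by $2M$, we see that it suffices to prove

$$\operatorname{Re}h_{n-1}(z)>S:=\sideset{}{'}\sum_{1\le i\le(n-1)/2}\gamma_{ij}\,|h_i(z)h_j(z)|\,\rho_iJ_i,\qquad J_i=\frac{q^{i-\sigma}\,|1-q^{1-z}|}{|1-q^{i-z}|\,|1-q^{i+1-z}|}.\tag{14}$$

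Here $j=n-1-i$, and the prime gives weight $1/2$ to a term with $i=j$. We have used that the terms $(i,j)$ and $(j,i)$ of (13) are complex conjugates.

**The point $\theta$ is not too small.** Put $\tau=1/\sin(\min(\theta,\pi/2))$ and $K=(R+1)/(R-1)$. We have

$$\varphi_\nu\le\arg(r(z)-2)=2\arctan\bigl(K\tan(\theta/2)\bigr).$$

Since $\Phi\ge\pi$, it follows that $\tan(\theta/2)\ge K^{-1}\tan(\pi/2g)$. Therefore

$$\tau\le\frac{q^{n-1}+1}{q^{n-1}-1}\quad(g=2),\qquad\quad \tau\le\frac K{\sin(\pi/g)}\le\frac{2K}{\sqrt3}\cdot\frac g3\quad(g\ge3).\tag{15}$$

**Bounds for the factors.** If $\arg u=\pm\theta$, then

$$|1-u|\ge\frac{\max(1,|u|)}\tau,\qquad \operatorname{Re}\frac u{u-1}=\frac12+\frac{|u|^2-1}{2|u-1|^2}\le\frac{1+\tau}2.\tag{16}$$

The first inequality bounds the distance from $1$ to a ray, applied to $u$ and to $1/u$. The second is clear for $\theta\ge\pi/2$. For $\theta<\pi/2$ it is the Cauchy–Schwarz inequality $(|u|^2-1)\sin\theta+2|u|\cos\theta\le|u|^2+1$.

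With $u=q^{z-m}$ we have

$$q^{-m}\mu_m=q^{-m}+(1-q^{-m})\frac u{u-1}.$$

So $\operatorname{Re}(q^{-m}\mu_m)\le(1+\tau)/2$ and $|1-q^{-m}\mu_m|\le\tau$. By (9) and Lemma 3,

$$\operatorname{Re}h_i(z)\ge1-e_i\,\frac{1+\tau}2,\qquad |h_i(z)|\le(1-e_i)+e_i\tau\le\tau.\tag{17}$$

Next, $1-q^{1-z}$ is a convex combination of $1$ and $1-q^{i-z}$. By (16), its modulus is at most $\tau|1-q^{i-z}|$. Applying (16) also to $q^{i+1-z}$ gives

$$J_i\le\tau^2\min(q^{i-\sigma},q^{-1}),\qquad J_1\le\tau\,q^{1-\sigma}.\tag{18}$$

For even $n$, the sum $\sum'\min(q^{i-\sigma},q^{-1})$ is at most $\frac1{q-1}$. For odd $n$, it is at most $\frac{q^{-1/2}}{q-1}+\frac1{2q}\le\frac1{q-1}$. By (12), (17), (18) and Lemma 3, inequality (14) therefore holds whenever

$$\frac{\Gamma_{n-1}}{q-1}\Bigl(\frac{1+\tau}2+w(\sigma-1)^g\,\tau^4\Bigr)<1.\tag{19}$$

### 5.4. The cases $q\ge3$, $n\ge4$ and $q=2$, $n\ge6$

Lemma 2 and (15) give the following upper bounds.

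| case | $\Gamma_{n-1}/(q-1)$ | $\tau$ | $w(\sigma-1)^g$ | left side of (19) |
|---|---|---|---|---|
| $q\ge3,\ n\ge4,\ g=2$ | $0.3$ | $14/13$ | $0.341$ | $0.45$ |
| $q\ge3,\ n\ge4,\ g=3$ | $0.3$ | $1.706$ | $0.2$ | $0.92$ |
| $q=2,\ n\ge6,\ g=2$ | $0.53$ | $33/31$ | $0.438$ | $0.85$ |
| $q=2,\ n\ge6,\ g=3$ | $0.136$ | $1.651$ | $0.29$ | $0.48$ |

When $g\ge3$ increases by one, the bound for $\tau$ grows by a factor of at most $4/3$. For $q\ge3$, the other two bounds are multiplied by $0.342$ and $0.584$. For $q=2$, they are multiplied by $0.168$ and $0.662$. So the bounds for both terms of (19) decrease, and (19) holds for all $g\ge2$.

### 5.5. The cases $q=2$, $n=4,5$

For $m\ne\sigma$, the point $\mu_m(z)$ lies on the circle whose diameter joins its real values at $\theta=0$ and $\theta=\pi$.

**Rank 4.** The diameter for $\mu_1$ is $[5/3,3]$, and $\operatorname{Re}\mu_2=5/2$. By (10),

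$$\operatorname{Re}h_3\ge1-\frac{3(1.119)+2.5(0.427)}7>0.36 .$$

Since $h_2=1-x_1\mu_1/3$ and $x_1<1$, we have $x_1|h_2|\le x_1(1-\frac59x_1)\le\frac9{20}$. Using $\gamma_{12}=x_1x_2$ and $J_1\le\tau/2$, we get

$$S\le\tfrac9{40}\,x_2\,w(1)^g\,\tau .$$

For $g=2$ we have $\tau\le9/7$, so $S<0.25$. For $g=3$ we have $\tau\le2.418$, so $S<0.28$. Each further increase of $g$ multiplies the bound by at most $0.662\cdot0.796\cdot\frac43<1$. So (14) holds.

**Rank 5.** The diameter for $\mu_1$ lies in $[1.738,\,2.547]$. Also $\operatorname{Re}\mu_2\le11.243$ and $\operatorname{Re}\mu_3\le3.9$. By (10),

$$\operatorname{Re}h_4\ge1-\frac{0.856(2.547)+0.471(11.243)+0.856(3.9)}{15}>0.279 .$$

We have $x_1|h_2|^2\le x_1(1-0.579x_1)^2\le0.256$ and $|h_3|\le\tau$. By (12), $\rho_1\le0.72^g$ and $\rho_2\le0.64^g$. Using $\gamma_{22}=x_1x_2^2x_3$ and (18), we get

$$S\le\bigl(2^{-3/2}\,\gamma_{13}\,(0.72)^g+0.064\,x_2^2x_3\,(0.64)^g\bigr)\,\tau^2 .$$

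For $g=2$ we have $\tau\le17/15$, so $S<0.25$. For $g=3$ we have $\tau^2\le100/27$, so $S<0.22$. Each further increase of $g$ multiplies the bound by at most $0.585\cdot0.72\cdot\frac{16}9<1$. So (14) holds.

This completes the proof of Theorem A. ∎

## 6. Number fields: proof of Theorem B

Let $F$ have discriminant $D$. Now let $\xi(s)=\xi(1-s)$ be its completed Dedekind zeta function, including the factor $|D|^{s/2}$. Put $\Xi(s)=s(s-1)\xi(s)$ and $\xi_1=\operatorname{Res}_{s=1}\xi$. Define $\xi_k,v_k,x_k,\gamma_{ij},\Gamma_N$ as before.

### 6.1. The formula

Weng's period [W4, KKS] is the following sum over the orderings $\pi_1\cdots\pi_n$ of $1,\dots,n$:

$$\sum_\pi\ \prod_{l<n}\frac1{\lambda_{\pi_l}-\lambda_{\pi_{l+1}}-1}\prod_{\substack{a<b\\ b\text{ precedes }a}}\frac{\xi(\lambda_a-\lambda_b)}{\xi(\lambda_a-\lambda_b+1)}.$$

Take its residues along $\lambda_a-\lambda_{a+1}=1$ for $a\le n-2$, put $\lambda_a-\lambda_n=z-a$, and multiply by $v_{n-1}\xi(z)$. Up to a constant factor, the result $Z_n(z)$ is the $SL_n$ zeta function. Its critical line is $\operatorname{Re}z=\sigma=n/2$.

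The residue is computed as in [WZ2]. An ordering contributes exactly when, for each $a\le n-2$, the letter $a+1$ either immediately follows $a$ or precedes it. So $1,\dots,n-1$ is cut into increasing intervals, these are listed in decreasing order, and $n$ is inserted at a break or at an end.

Suppose the intervals have lengths $k_l$, with $i$ letters after $n$ and $j$ letters before it. The zeta quotients telescope to

$$\frac{\xi(z-i)\prod_l v_{k_l}}{\xi(z)\,v_{n-1}}.$$

Adjacent intervals of lengths $k,k'$ give the denominator $-(k+k')$. An interval of length $k$ just after $n$ gives $-(z-i+k)$, and one just before $n$ gives $-(n-z-j+k)$. Thus **(3) and (4) hold with each $1-q^u$ replaced by $-u$.**

In Lemma 1, replace $v_k$ by $v_k\log q$ and let $q\to1$. This gives

$$i\,z\,a_i(z)=-\sum_{k=1}^ik\beta_k\,a_{i-k}(z-k),\qquad \beta_k:=\sum_{m<k}v_{k-m}a_m(k).$$

Consequently

$$(n-1)Z_n(z)=\sum_{k=1}^{n-1}k\beta_k\Bigl(\frac{Z_{n-k}(z)}{z-n}-\frac{Z_{n-k}(z-k)}z\Bigr).$$

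By (3), $Z_n$ has at most simple poles at $0,1,\dots,n$, with residue $\beta_n$ at $n$ and $-\beta_n$ at $0$. By induction, the recursion shows that the residues at $1,\dots,n-1$ vanish. Hence

$$p(z)=z(z-n)Z_n(z)/v_{n-1}$$

is entire.

Put $H(z)=z\xi(z)=\Xi(z)/(z-1)$ and

$$h_i(z)=-\frac{z\,a_i(z)}{v_i}=1-\sum_{m=1}^{i-1}\frac{\gamma_{m,i-m}\,h_m(i)}i\cdot\frac z{z-m}.\tag{20}$$

Following the splitting used in [LS, KKS], we write $p(z)=E(z)+E(n-z)$, where

$$E(z)=H(z)\,h_{n-1}(n-z)-\frac12\sum_{\substack{i+j=n-1\\ i,j\ge1}}\gamma_{ij}\,h_i(z)\,h_j(n-z)\,\xi(z-i).$$

### 6.2. Uniform estimates

Let $n\ge3$ and $Q=n|D|$. By Hermite's theorem, it suffices to treat sufficiently large $Q$. Below, all implied constants and all constants $c>0$ are absolute, and $o(1)$ refers to $Q\to\infty$.

We use the classical inequality (compare [LS])

$$|\Xi(s-u)|\le|\Xi(s)|\qquad\text{for } u\ge1,\ \ \operatorname{Re}s\ge\tfrac{u+1}2.\tag{21}$$

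To prove it, pair the zeros $\frac12\pm b+\mathrm i\gamma$ in the Hadamard product, where $|b|\le\frac12$. Put $x=\operatorname{Re}s-\frac12$, $x'=x-u$ and $y=\operatorname{Im}s-\gamma$. The squared moduli of the paired factors at $s$ and at $s-u$ differ by

$$(x^2-x'^2)(x^2+x'^2+2y^2-2b^2).$$

This is nonnegative, since $x^2\ge x'^2$ and $x^2+x'^2\ge\frac12$. Zeros with $b=0$ are treated singly.

The function $\ell=\operatorname{Re}(\Xi'/\Xi)$ is positive and harmonic on $\operatorname{Re}s>1$. Stirling's formula and the Euler product give $\ell(s)\ge\frac12\log|D|+\frac14\log\operatorname{Re}s$ once $\operatorname{Re}s$ exceeds an absolute constant. By Harnack's inequality,

$$\ell(s)\ge c\log(|D|\operatorname{Re}s)\qquad(\operatorname{Re}s\ge5/4).\tag{22}$$

Put $\Lambda(t)=\ell(\sigma+\mathrm it)$, so that $\Lambda(t)\gg\log Q$. Harnack's inequality also gives, for large $Q$,

$$\ell(s)\asymp\Lambda(t),\qquad\operatorname{Re}\frac{H'}H(s)\asymp\Lambda(t)\qquad\bigl(|s-\sigma-\mathrm it|\le\tfrac14\bigr).\tag{23}$$

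We have $x_k\le3\,\Xi(k)/\Xi(k+1)\le3$. By (22), $x_k\le\frac12$ for all $k$ beyond an absolute bound. By (23), $x_{\lfloor n/2\rfloor}\le3e^{-c\Lambda(0)}$. So (7) gives

$$\Gamma_N\ll2^{-N},\qquad \Gamma_{n-1}\ll2^{-n}e^{-c\Lambda(0)}.$$

Thus $\eta:=n^2\Gamma_{n-1}$ satisfies $\eta\Lambda(0)=o(1)$.

Let $C_i$ be the supremum of $|h_m(z)|$ over $m\le i$ and real $z\ge m+1$. By (20), $C_i\le(1+i\Gamma_i)C_{i-1}$. So the numbers $h_m(i)$ with $m<i$ are bounded by an absolute constant.

Write $d(z)=\min(1,\operatorname{dist}(z,\mathbb Z))$. In each term of $E$, the factors have disjoint sets of simple poles, all at integers. So (20) and (21) give, for $\operatorname{Re}z\ge\sigma-\frac14$,

$$\frac{E}{H}=1+O\Bigl(\frac\eta{d(z)}\Bigr),\qquad \frac pH=1+V+O\Bigl(\frac{(1+|V|)\,\eta}{d(z)}\Bigr),\qquad V(z):=\frac{H(n-z)}{H(z)}.\tag{24}$$

### 6.3. Excluding zeros off the line

Let $z=\sigma+\delta+\mathrm it$. Since $p(z)=p(n-z)$, we may assume $\delta\ge0$.

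**(a) The range $\delta\ge1/8$.** Put $u=\min(2\delta,n/8)\ge\frac14$. Then $\operatorname{Re}z-u\ge7n/16$, so (21) and (22) give

$$|\Xi(n-z)|=|\Xi(z-n+1)|\le|\Xi(z-u)|\le Q^{-cu}|\Xi(z)|.$$

Hence $|V|\le Q^{-cu}\,|z-1|/|z-n+1|$.

Suppose $d(z)\ge1/16$. If $\delta\le n/16$, the last quotient is $O(1)$. Otherwise it is $O(n)$, and $u=n/8$. In both cases $V=o(1)$, so $p/H=1+o(1)$.

Since $p/H$ is holomorphic here, the maximum principle extends this estimate to the omitted discs around the integers. So $p(z)\ne0$.

**(b) The range $1/\Lambda(t)\le\delta\le1/8$.** By (23), $|V|\le e^{-c}$. We also have $1/d(z)\ll\Lambda(0)$. This is clear for $|t|\ge\frac14$. For $|t|<\frac14$ it follows from $d(z)\ge\delta$ and $\Lambda(t)\asymp\Lambda(0)$. So (24) gives

$$|p/H|\ge1-e^{-c}-o(1)>0 .$$

**(c) The range $0\le\delta\le1/\Lambda$, where $\Lambda=\Lambda(t)$.** Take a disc centred at $\sigma+\mathrm it$ of radius $2/\Lambda$ or $4/\Lambda$, chosen so that its boundary is at distance at least $1/\Lambda$ from $\sigma$. As in (b), $E/H=1+o(1)$ on the boundary.

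The only possible pole of $E/H$ in the disc is a simple one at $\sigma$. Its residue $\kappa$ is real and $O(\eta)$. If this pole occurs, then $\Lambda\asymp\Lambda(0)$, and we subtract from $E(s)$ the function

$$\kappa\,\frac{\sqrt{H(s)H(n-s)}}{s-\sigma}.$$

The square root is taken on the strip $|\operatorname{Re}s-\sigma|\le\frac14$ and is positive on the real axis. The subtracted function is real on the real axis and odd under $s\mapsto n-s$. So the identity $p(s)=E(s)+E(n-s)$ is preserved. By (23), $V=O(1)$ on the disc, so $E/H$ changes on the boundary by $O(\eta\Lambda)=o(1)$.

Now $E/H$ is holomorphic in the disc, and it equals $1+o(1)$ there by the maximum principle. Cauchy's estimate gives $(E/H)'=o(\Lambda)$ within distance $1/\Lambda$ of the centre. By (23), $\operatorname{Re}(E'/E)>0$ in that smaller disc.

For $\delta>0$ this gives

$$|E(z)|>|E(n-\bar z)|=|E(n-z)|,$$

so $p(z)\ne0$.

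On the critical line we have $p=2\operatorname{Re}E$, where $E\ne0$ and $\frac d{dt}\arg E=\operatorname{Re}(E'/E)>0$. So every zero on the line is simple. This proves Theorem B. ∎
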